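\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bf\Large Asymptotic Stability of Harmonic Maps with Potential\\ from $\R^2$ into $S^2$ under the Landau-Lifshitz Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The easy-axis Landau-Lifshitz equation on $\R^2$ has precessing solitons of every nonzero degree, which are harmonic maps with potential. We prove that they are asymptotically stable under equivariant perturbations, for every degree and every admissible frequency. A regular solution which starts close to a soliton in the energy norm is global, and it splits in that norm into a nearby soliton and a free spin wave. No spectral hypothesis is made: we show, without numerical computation, that the linearized operator has no internal modes, threshold resonances or embedded eigenvalues.
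\end{abstract}

\section{Introduction}

Let $S^2$ be the unit sphere of $\R^3=\mathbb{C}\oplus\R$, let $e_3=(0,0,1)$, and let $R=e_3\times$ be the generator of the rotations about $e_3$. The Landau-Lifshitz equation of a planar ferromagnet with easy axis $e_3$ is
\begin{equation}\label{LL}
u_t=u\times(\Delta u+\lambda u_3e_3),\qquad u(t):\R^2\to S^2,\quad \lambda>0 .
\end{equation}
A map is called \emph{$m$-equivariant} if it has the form $e^{m\theta R}v(r)$ in polar coordinates. Consider in particular
$$Q=e^{m\theta R}(\sin h(r),0,\cos h(r)),\qquad m\in\mathbb{Z}\setminus\{0\}.$$
The precessing map $e^{\omega tR}Q$ solves (\ref{LL}) exactly when $Q$ is a harmonic map with potential $\frac\lambda2(1-u_3^2)-\omega(1+u_3)$. For maps joining the two poles, this is the problem
\begin{equation}\label{ode}
h''+\frac{h'}r=\Big(\frac{m^2}{r^2}+\lambda\Big)\sin h\cos h+\omega\sin h,\qquad h(0)=0,\quad h(\infty)=\pi .
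\end{equation}

These are the topological magnetic solitons of the physics literature \cite{KIK}. Gustafson and Shatah \cite{GS} constructed them for small $\omega>0$, proved orbital stability under equivariant perturbations, and solved the Cauchy problem globally for a class of large data. Jiang \cite[Theorems 1.1 and 6.3]{J} found the exact range of existence: (\ref{ode}) has a solution with $0<h<\pi$ if and only if $0<\omega<\lambda/|m|$. His solutions satisfy $h'>0$, tend to $\pi$ exponentially, and have an expansion $h=ar^{|m|}+O(r^{|m|+2})$ with $a>0$ at the origin. We call any solution with these properties a \emph{profile}.

Orbital stability does not tell whether a perturbed soliton settles down or keeps oscillating. For $\lambda=0$, where the solitons are harmonic maps, this question has been studied in depth. In the equivariant energy space, harmonic maps are asymptotically stable if $|m|\ge3$, by the work of Gustafson, Kang, Nakanishi and Tsai \cite{GKT,GNT}. For $|m|=2$ see \cite{BPT}. For $|m|=1$ they are unstable \cite{BT}, and nearby solutions can blow up \cite{MRR,P}. For anisotropic equations there are asymptotic stability theorems for one-dimensional solitons and domain walls \cite{Ba,IMS,LWZ}. To our knowledge there is none for the solitons (\ref{ode}), in any degree or range of frequencies. The following theorem treats all of them.

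\begin{thm}\label{main}
Let $m\ne0$ and $0<\omega_0<\lambda/|m|$. Every profile of frequency $\omega_0$ lies on a smooth curve $h_\omega$ of solutions of (\ref{ode}), defined for $\omega$ near $\omega_0$. Denote the corresponding maps by $Q_\omega$. There are $\varepsilon_0,C>0$ with the following property. If $u_0:\R^2\to S^2$ is $m$-equivariant, $u_0-Q_{\omega_0}\in H^3$, and
$$\varepsilon:=\|u_0-Q_{\omega_0}\|_{H^1}\le\varepsilon_0,$$
then the solution of (\ref{LL}) with $u(0)=u_0$ exists in $Q_{\omega_0}+H^3$ for all $t\ge0$, and there are $\omega_+$, $\gamma\in C^1[0,\infty)$ and $\psi_+\in H^1(\R^2;\mathbb{C})$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\big\|u(t)-e^{\gamma(t)R}Q_{\omega_+}-\big(e^{it(\lambda-\Delta)}\psi_+,\,0\big)\big\|_{H^1}=0 .
\end{equation}
Moreover $\gamma'(t)\to\omega_+$, and
$$|\omega_+-\omega_0|+\|\psi_+\|_{H^1}+\sup_{t\ge0}\|u(t)-e^{\gamma(t)R}Q_{\omega_0}\|_{H^1}\le C\varepsilon .$$
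\end{thm}

\begin{rem}
The $H^3$ assumption serves only to have a local solution. The numbers $\varepsilon_0$ and $C$ do not depend on the $H^3$ norm, and the data need no spatial weight. The case $|m|=1$ is included, in contrast with the isotropic equation.
\end{rem}

\begin{rem}
We make no claim about perturbations which are not equivariant. For those, Sheka, Ivanov and Mertens \cite{SIM} found internal modes by asymptotic and numerical methods.
\end{rem}

The main difficulty is spectral. For $\lambda=0$ the linearized operator is scalar and factorizes. For $\lambda>0$ it is a non-selfadjoint system whose coefficients are not explicit. In such situations the required spectral properties are usually assumed, or verified by computer as in the recent work \cite{LPPSS} on the abelian Higgs vortex. We derive them from Pohozaev type identities for (\ref{ode}). Internal modes and threshold resonances are excluded by a Hardy inequality. Embedded eigenvalues are excluded by following the fastest decaying solution inward and showing that it never changes sign. For nonlinear Schr\"odinger ground states, embedded eigenvalues were recently excluded by O.D.E. arguments in \cite{CGP,LY,K}, and positivity arguments of this general kind appear in \cite{CGP,LY}.

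The nonlinear part uses the modulation method (see \cite{Cu}), a device of Beceanu \cite{Be} for time-dependent phases, and the generalized Hasimoto transform \cite{CSU,GKT} with two components as in \cite{BIKT}. We apply the transform only to high frequencies, where its linear terms are small.

Section 2 contains pointwise estimates for the profile. Section 3 deals with the eigenvalue problem, and Section 4 with space-time estimates for the linearized flow. Theorem \ref{main} is proved in Section 5, and Section 6 gives some consequences.

\medskip
\noindent\textbf{Convention:} After a scaling and a reflection, $\lambda=1$ and $m\ge1$. For functions of $r$, the norms $\|\cdot\|_p$ and the product $\la\cdot,\cdot\ra$ refer to $r\,dr$, and $\Delta=\partial_r^2+r^{-1}\partial_r$, $\Delta_j=\Delta-j^2/r^2$. Constants may depend on the profile. The letter $W$ denotes a weight $e^{-r/C}$, where $C$ may increase from line to line.

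\section{Qualitative analysis of the profile}

Fix a profile $h$ of frequency $\omega$, and put
$$s=\sin h,\quad c=\cos h,\quad \kappa=\sqrt{1-\omega},\quad B=1+\frac{m^2}{r^2},\quad n=rs^2,$$
$$p=\frac{h'}{s},\qquad P=rp,\qquad \beta=B-p^2,\qquad U=s^2\beta .$$
Let $r_e$ be the zero of $c$. We have $P\to m$ as $r\to0$. Linearizing (\ref{ode}) at $\pi$ shows that $s$ is asymptotic to a multiple of $r^{-1/2}e^{-\kappa r}$ and that $p\to\kappa$ as $r\to\infty$. By definition, $c'=-s^2p$, $s'=scp$ and $r^2(1-\beta)=P^2-m^2$. Equation (\ref{ode}) gives
\begin{equation}\label{sys}
P'=r(\omega+c\beta),\qquad r\beta'=2(1-\beta)-2P(\omega+c\beta).
\end{equation}
From these we obtain the Pohozaev identity in the form
\begin{equation}\label{poh}
(r^2U)'=2rs^2(1-\omega P),
\end{equation}
where $r^2U$ vanishes at $0$ and at $\infty$.

\begin{lem}\label{l1}
On $(0,\infty)$ we have $U<2\omega(1+c)$, $P'>0$ and $0<\beta<1$.
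\end{lem}

\begin{proof}
By (\ref{poh}),
$$\big(r^2[2\omega(1+c)-U]\big)'=2r(1+c)(c+2\omega-1),\qquad \big(r^2[s^2-U]\big)'=2rs^2P(c+\omega).$$
Each of the two differentiated functions vanishes at both ends, and first increases and then decreases. Hence $U<2\omega(1+c)$ and $\beta<1$.

Let $j=\omega+c\beta$. Where $c\le0$, the bound $\beta<2\omega/(1+|c|)$ gives $j>0$. By (\ref{poh}), $\beta(0+)=(1-m\omega)/(m+1)>0$, so $j>0$ near $0$. At a first zero of $j$ we would have $c>0$ and $\beta<0$, and hence
$$j'=-s^2p\beta+2c(1-\beta)/r>0,$$
which is impossible. Thus $P$ increases strictly from $m$ to $\infty$. Now (\ref{poh}) shows that $r^2U$ also first increases and then decreases, so $U>0$.
\end{proof}

Let $\sigma(r)=2r^{-2}\int_0^rn(t)\,dt$ be the mean value of $s^2$ on the disc of radius $r$. Since $P$ is increasing and $P\ge1$, (\ref{poh}) gives
\begin{equation}\label{mean}
(1-\omega P)\,\sigma\le U\le\kappa^2\sigma .
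\end{equation}

\begin{lem}\label{l2}
We have $U\le\kappa^2\min\{1,1-c\}$ and $U\le4\omega/3$.
\end{lem}

\begin{proof}
Clearly $\sigma\le1$. Also $(r^2(1-c))'=r(2(1-c)+s^2P)\ge2n$, so $\sigma\le1-c$. This proves the first bound.

For the second it suffices to show $s\beta\le4\omega/3$. This function vanishes at both ends. Consider a point where it attains its maximum. If $c\le-1/2$ there, then
$$s\beta=U/s<2\omega\sqrt{(1+c)/(1-c)}\le2\omega/\sqrt3<4\omega/3 .$$
Suppose $c>-1/2$. By (\ref{sys}), $r(s\beta)'=sN$ with $N=2(1-\beta)-P(2\omega+c\beta)$. At the maximum, $N=0$ and $r\beta'=-cP\beta$. Therefore
$$0\ge rN'=P\beta(P+2c)-r^2(\omega+c\beta)(2\omega+c\beta)=P\beta(P+2c)-\frac{2(P^2-m^2)}P(\omega+c\beta).$$
This says that $\beta(P^3+2cm^2)\le2\omega(P^2-m^2)$. As $P>m\ge1$, we conclude that
$$\beta\le2\omega\frac{P^2-m^2}{P^3-m^2}\le2\omega\frac{P^2-1}{P^3-1}\le\frac{4\omega}3 .\qedhere$$
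\end{proof}

\begin{lem}\label{l3}
There are $r_0>0$ and $\Gamma\ge1$ such that

$(i)$ $n$ and $U$ are nonincreasing on $[r_0,\infty)$;

$(ii)$ $n(r)\le\Gamma n(r')$ whenever $0<r\le r'\le r_0$;

$(iii)$ $U\le\kappa^2/\Gamma$ on $(0,\infty)$.
\end{lem}

\begin{proof}
The function $rn'/n=1+2cP$ is positive on $(0,r_e]$ and decreases to $-\infty$ afterwards. So $n$ increases up to some $r_*>r_e$ and then decreases.

Next, $(r^2(s^2-\sigma))'=r^2(s^2)'$, and $r^2(s^2-\sigma)$ is negative at infinity. So $s^2-\sigma$ changes sign exactly once, from positive to negative, at some $r_\sigma>r_e$. Since $r\sigma'=2(s^2-\sigma)$, we have $\max\sigma=s^2(r_\sigma)$. Take
$$r_0=\max\{r_*,r_\sigma\},\qquad \Gamma=s(r_\sigma)^{-2}.$$
Then $(iii)$ follows from (\ref{mean}).

For $r\ge r_\sigma$ we have $U\ge s^2(1-\omega P)$. This follows from (\ref{mean}) if $\omega P\le1$, and from $U>0$ otherwise. Hence $rU'=2s^2(1-\omega P)-2U\le0$, which proves $(i)$.

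Statement $(ii)$ is clear if $r'\le r_*$. Otherwise $r_e<r'\le r_\sigma$, and $n(r)\le r'=n(r')/s^2(r')\le\Gamma n(r')$.
\end{proof}

\section{The eigenvalue problem of the linearized equation}

As computed in Section 5, the linearization of (\ref{LL}) in the frame rotating with the soliton is $z_t=\cL z$, where $\cL(z_1,z_2)=(L_-z_2,-L_+z_1)$ and
$$L_-=-\Delta+Bc^2-h'^2+\omega c,\qquad L_+=-\Delta+B(c^2-s^2)+\omega c=L_--U .$$
Both operators have the form $-\Delta_m+\kappa^2+O(W)$. They are selfadjoint on the functions $f$ with $e^{im\theta}f\in H^2(\R^2)$. By (\ref{ode}), $L_-s=0$. Hence
\begin{equation}\label{gs}
L_-(s\zeta)=-\frac sn(n\zeta')',\qquad \la L_-(s\zeta),s\zeta\ra=\int_0^\infty n\zeta'^2dr .
\end{equation}
Let $\dot H$ be the completion of $C_c^\infty(0,\infty)$ in the norm $\|f'\|_2+\|f/r\|_2$. The quadratic form of $L_--\kappa^2$ is continuous on $\dot H$. In this section all functions are real. We put $\delta=U/\kappa^2\in(0,1]$, and we let $r_1$ be the radius at which $c=-\omega$.

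\begin{lem}\label{hardy}
If $f\in\dot H$ and $f(r_1)=0$, then
$$\la(L_--\kappa^2)f,f\ra\ge\kappa^2\int_0^\infty\Big(\frac{m^2}{r^2}+\frac{\delta}{2-\delta}\Big)f^2\,r\,dr .$$
\end{lem}

\begin{proof}
By density, we may assume that $f=s\zeta$ is smooth and compactly supported in $(0,r_1)$ or in $(r_1,\infty)$. For any smooth $Y$ on that interval, expanding $\int n(\zeta'-Y\zeta)^2dr\ge0$ gives
$$\la L_-f,f\ra\ge\int Tf^2\,r\,dr,\qquad T=-\frac{(nY)'}n-Y^2 .$$
Take $Y=-p/(\alpha(c+\omega))$ with a constant $\alpha>0$. By (\ref{sys}),
\begin{equation}\label{T}
\alpha^2(c+\omega)^2\,T=\alpha(c+\omega)(\omega+cB)+(B-\beta)\big[\alpha(1+\omega c)-1\big].
\end{equation}
We must choose $\alpha$ so that $T\ge\kappa^2\big(m^2/r^2+2/(2-\delta)\big)$.

Case I: $r<r_1$. Take $\alpha=1/(1-\omega^2)$. Then (\ref{T}) becomes
$$T=\kappa^2(1+\omega)\Big[\frac{m^2}{r^2}+1+\frac{\omega(1-\beta)}{c+\omega}\Big].$$
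By Lemma \ref{l2}, $\delta\le1-c$. This gives both $\beta\le\kappa^2/(1+c)$ and $1+c\le2-\delta$, so that
$$\frac{1-\beta}{c+\omega}\ge\frac1{1+c}\ge\frac1{2-\delta}.$$
It remains to check that $(1+\omega)(2+\omega-\delta)\ge2$. If $\omega\ge3/7$, the left side is at least $(1+\omega)^2>2$. If $\omega\le3/7$, then $\delta\le4\omega/(3\kappa^2)\le7\omega/3$, and the left side is at least $2+\frac23\omega(1-2\omega)>2$.

Case II: $r>r_1$. Take $\alpha=\kappa^{-2}$ and write $k=1+c\in(0,\kappa^2)$. Then $\alpha(1+\omega c)-1=\alpha\omega k$, and the coefficient of $m^2/r^2$ in (\ref{T}) is $\alpha(c+\omega)^2+\omega$. Hence
$$T\ge\kappa^2\Big[\frac{m^2}{r^2}+1+\frac{\omega k(1-\beta)}{(\kappa^2-k)^2}\Big].$$
By Lemma \ref{l1}, $\delta\le2\omega k/\kappa^2$ and $1-\beta\ge(2\kappa^2-k)/(2-k)\ge\kappa^2-k$. So the last term in the bracket is at least $\omega k/(\kappa^2-\omega k)\ge\delta/(2-\delta)$.
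\end{proof}

For $f\in\dot H$ and $g\in\dot H\cap L^2$ define
$$\cQ(f,g)=2\la(L_--\kappa^2)f,f\ra+2\la(L_-+\kappa^2)g,g\ra-\la U(f+g),f+g\ra .$$

\begin{lem}\label{pos}
If $f+g\ne0$ and $\la f+g,s\ra=0$, then $\cQ(f,g)>0$.
\end{lem}

\begin{proof}
Replacing $(f,g)$ by $(f+ts,g-ts)$ changes $\cQ$ by $-4t\kappa^2\la f+g,s\ra=0$. We may therefore assume $f(r_1)=0$. By Lemma \ref{hardy} and $L_-\ge0$,
\begin{align*}
\kappa^{-2}\cQ(f,g)&\ge\int\Big[\frac{2m^2}{r^2}f^2+\frac{2\delta}{2-\delta}f^2+2g^2-\delta(f+g)^2\Big]r\,dr\\
&=\int\Big[\frac{2m^2}{r^2}f^2+(2-\delta)\Big(g-\frac{\delta f}{2-\delta}\Big)^2\Big]r\,dr>0 .\qedhere
\end{align*}
\end{proof}

\begin{coro}\label{branch}
We have $\la L_+f,f\ra>0$ for all nonzero $f\in\dot H\cap L^2$ orthogonal to $s$. The profile lies on a smooth curve $h_\omega$ of solutions of (\ref{ode}), along which
\begin{equation}\label{dec}
(1+r^{-1})|\partial_\omega^js|+|\partial_\omega^j(1+c)|+|\partial_\omega^jh'|+|\partial_\omega^{j+1}h|\lesssim W,\qquad j=0,1 .
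\end{equation}
The function $\rho=\partial_\omega h$ satisfies $L_+\rho=-s$ and $\la\rho,s\ra\ne0$.
\end{coro}

\begin{proof}
The first claim holds because $\la L_+f,f\ra=\cQ(f/2,f/2)$. On the other hand, $\la L_+s,s\ra=-\la Us,s\ra<0$. A nonzero element of $\ker L_+$ would span with $s$ a plane on which $L_+\le0$, and this plane would meet $s^\perp$. Hence $\ker L_+=0$.

Fix a small $a>0$. The operator $L_+$ maps $\{f:e^{a\la r\ra+im\theta}f\in W^{2,4}(\R^2)\}$ to $\{f:e^{a\la r\ra}f\in L^4\}$. It is an injective compact perturbation of the isomorphism $-\Delta_m+\kappa^2$, so it is an isomorphism. Functions in the first space satisfy $|f'|+(1+r^{-1})|f|\lesssim e^{-ar}$. Therefore equation (\ref{ode}) for $h+f$ defines a smooth map between these spaces, and the implicit function theorem gives the curve and (\ref{dec}).

Differentiating (\ref{ode}) in $\omega$ gives $L_+\rho=-s$. If $\la\rho,s\ra=0$, then $\la L_+\rho,\rho\ra=0$, contrary to the first claim.
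\end{proof}

The eigenvalues $\pm i\mu$ of $\cL$, with $\mu>0$, correspond to the system $L_-z_2=\mu z_1$, $L_+z_1=\mu z_2$. With $z_1=f+g$ and $z_2=f-g$, it reads
\begin{equation}\label{ev}
(L_--\mu)f=\tfrac12U(f+g),\qquad (L_-+\mu)g=\tfrac12U(f+g).
\end{equation}
The essential spectrum corresponds to $\mu\ge\kappa^2$.

\begin{thm}\label{noev}
Let $\mu>0$, and let $f\in\dot H$ and $g\in\dot H\cap L^2$ solve (\ref{ev}). If $\mu\ne\kappa^2$, assume also that $f\in L^2$. Then $f=g=0$.
\end{thm}

\begin{proof}
Pairing $L_-z_2=\mu z_1$ with $s$ gives $\la z_1,s\ra=0$.

\emph{Step 1: the case $\mu\le\kappa^2$.} Multiply the equations (\ref{ev}) by $f$ and $g$. If $\mu=\kappa^2$ we get $\cQ(f,g)=0$. If $\mu<\kappa^2$ we get
$$\cQ(f,g)=2(\mu-\kappa^2)\la z_1,z_2\ra=2(1-\kappa^2/\mu)\la L_-z_2,z_2\ra\le0 .$$
By Lemma \ref{pos}, $z_1=0$, and then $z_2=0$.

\emph{Step 2: reformulation for $\mu>\kappa^2$.} Suppose $(f,g)\ne0$. The system for $r^{1/2}(f,g)$ is an integrable perturbation at infinity of a constant coefficient system, with exponents $\pm i\sqrt{\mu-\kappa^2}$ and $\pm l$, where $l=\sqrt{\mu+\kappa^2}$. By Levinson's theorem \cite[Ch.~3, Theorem 8.1]{CL}, it has a fundamental system asymptotic to the unperturbed one. Since $f,g\in L^2$, we can normalize so that
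$$g\sim r^{-1/2}e^{-lr},\qquad g'\sim-lg,\qquad |f|+|f'|=o(g)\qquad(r\to\infty).$$
Put $\zeta=z_1/s$ and $\eta=-z_2/s$. As $l>\kappa$, these functions are positive with negative derivatives for large $r$, and they tend to $0$ together with their derivatives. We shall prove that $\zeta>0$ everywhere, which contradicts $\la z_1,s\ra=0$.

Take $r_0$ and $\Gamma$ from Lemma \ref{l3}. We use the variable $\tau=\int_r^{r_0}dt/n(t)$, which runs from $-\infty$ to $+\infty$ as $r$ decreases from $\infty$ to $0$. A dot denotes $d/d\tau$. Let
$$w=\mu n^2,\qquad d=U/\mu,\qquad y=\zeta-\eta .$$
By (\ref{gs}), the system becomes
\begin{equation}\label{tau}
\ddot\zeta=w(\eta-d\zeta),\qquad\ddot\eta=w\zeta,\qquad\ddot y=-w(y+d\zeta).
\end{equation}
Lemma \ref{l3} says that $w$ and $d$ are nondecreasing for $\tau\le0$, that $0<d<d_0:=1/\Gamma\le1$, and that
\begin{equation}\label{ww}
d_0^2\,w(\tau')\le w(\tau)\qquad\text{for }0\le\tau\le\tau'.
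\end{equation}
Call a point $\tau$ \emph{good} if $y\le0$, $\zeta>0$, $\dot\zeta>0$ and $\dot\eta>0$ at $\tau$.

\emph{Step 3: every $\tau\le0$ is good.} Let $(-\infty,\tau')$ be the largest half-line in $(-\infty,0)$ on which $\dot\zeta>0$. On it, $\phi=d\zeta$ is positive and nondecreasing. The function $E=\dot y^2/w+(y+\phi)^2$ satisfies
$$\dot E=-\dot w\dot y^2/w^2+2(y+\phi)\dot\phi\le2\sqrt E\,\dot\phi .$$
Both $E$ and $\phi$ tend to $0$ at $-\infty$, since $\dot y^2/w=(dy/dr)^2/\mu$. Hence $\sqrt E\le\phi$, and so $y\le0$. Then $\ddot\zeta\ge w(1-d)\zeta>0$ and $\ddot\eta>0$. It follows that $\tau'=0$ and that all $\tau\le0$ are good.

\emph{Step 4: the region $\tau\ge0$.} The function $y$ is analytic and not identically zero, so its zeros are isolated. Starting from a good point, all later points are good as long as $y\le0$, because $\ddot\zeta$ and $\ddot\eta$ stay positive. It remains to cross a component $(\tau_1,\tau_3)$ of $\{y>0\}$ whose left end is good.

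On this interval $\ddot\eta\ge w\eta$. So $\eta>0$, $\dot\eta>0$ and $\zeta>y>0$ there. If $\tau_3=\infty$, we are done. Otherwise we have to show that $\dot\zeta(\tau_3)>0$, so that $\tau_3$ is good. By (\ref{tau}), $y$ is concave on the interval. Let $y_*=y(\tau_2)$ be its maximum, and put
$$w_-=\min_{[\tau_1,\tau_2]}w,\qquad w_+=\max_{[\tau_2,\tau_3]}w .$$

On $[\tau_1,\tau_2]$ let $I(\tau)=\int_\tau^{\tau_2}w\zeta$. Then $0\le\dot y=\int_\tau^{\tau_2}w(y+d\zeta)\le(1+d_0)I$, and hence
$$-\frac{d}{d\tau}I^2=2Iw\zeta\ge\frac{2w_-\,y\dot y}{1+d_0}.$$
Integrating, we obtain
\begin{equation}\label{gain}
\dot\zeta(\tau_2)=\dot\eta(\tau_2)>I(\tau_1)\ge y_*\sqrt{\frac{w_-}{1+d_0}} .
\end{equation}

On $[\tau_2,\tau_3]$ let $K(\tau)=\int_{\tau_2}^\tau w(1+d)y$. Then $K\le-\dot y$, and hence $\frac d{d\tau}K^2\le-2w_+(1+d_0)y\dot y$. Thus $K(\tau_3)\le y_*\sqrt{w_+(1+d_0)}$. Since $\ddot\zeta=w((1-d)\eta-d\,y)\ge-w\,d\,y$, we obtain
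\begin{equation}\label{loss}
\dot\zeta(\tau_2)-\dot\zeta(\tau_3)\le\frac{d_0}{1+d_0}K(\tau_3)\le y_*\sqrt{\frac{d_0^2w_+}{1+d_0}} .
\end{equation}
By (\ref{ww}), $d_0^2w_+\le w_-$. So (\ref{gain}) and (\ref{loss}) give $\dot\zeta(\tau_3)>0$. By induction over the components, $\zeta>0$ everywhere.
\end{proof}

\section{Space-time estimates for the linearized equation}

On a time interval $[0,T)$, with $T\le\infty$, we use the norms
$$\|f\|_{L^2_a}=\|\la r\ra^af\|_2,\qquad \|w\|_S=\|w\|_{L^\infty_tL^2}+\|w\|_{L^4_tL^4}+\|w\|_{L^2_tL^2_{-3}},$$
and the sum space $S'=L^2_tL^2_3+L^{4/3}_tL^{4/3}$. All constants are independent of $T$. We write $P_{>M}$ for a smooth cutoff to the frequencies $|\xi|\gtrsim M$ in $\R^2$.

\begin{lem}\label{free}
Let $w_t=i\Delta w+G_1+G_2$ on $[0,T)\times\R^2$, and put
$$D_1=\|G_1\|_{L^2_tL^2_3},\qquad D_2=\|w(0)\|_2+\|G_2\|_{L_t^{4/3}L^{4/3}}.$$

$(a)$ For $M\ge1$, $\|P_{>M}w\|_S\lesssim M^{-1/2}D_1+D_2$.

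$(b)$ If $w,G_1,G_2$ have angular dependence $e^{im\theta}$ with $m\ge1$, then $\|w\|_S+\|w/r\|_{L^2_tL^2}\lesssim D_1+D_2$. If moreover $T=\infty$, then $e^{-it\Delta}w(t)$ converges in $L^2$.

$(c)$ If they have angular dependence $e^{ij\theta}$ with $j\in\mathbb{Z}$, then $\|w\|_{L^2_tL^\infty}\lesssim T^{1/2}D_1+D_2$.
\end{lem}

\begin{proof}
We combine known estimates. Write $\mathcal DG=\int_0^te^{i(t-t')\Delta}G(t')dt'$. Besides the Strichartz estimates, we have
\begin{align*}
\||\nabla|^{1/2}e^{it\Delta}f\|_{L^2_tL^2_{-3}}&\lesssim\|f\|_2,&\|\nabla\mathcal DG\|_{L^2_tL^2_{-3}}&\lesssim\|G\|_{L^2_tL^2_3},\\
\|r^{-1}e^{it\Delta}f\|_{L^2_tL^2}&\lesssim\|f\|_2,&\|r^{-1}\mathcal DG\|_{L^2_tL^2}&\lesssim\|rG\|_{L^2_tL^2}.
\end{align*}
The first line is local smoothing \cite{KPV}. The second holds in dimensions at least three \cite{KY}. It applies in case $(b)$, because $r^{-m}\Delta_mr^m$ is the radial Laplacian of $\R^{2m+2}$. The estimates which have a smoothing norm on one side and a Strichartz norm on the other follow by duality and the Christ-Kiselev lemma \cite{CK}. This proves $(b)$.

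It also proves $(a)$, since $M^{1/2}|\nabla|^{-1/2}P_{>M}$ and $M\nabla\Delta^{-1}P_{>M}$ are convolutions with kernels bounded in $L^1(\la x\ra^3dx)$, uniformly in $M\ge1$.

Finally, Tao \cite{T} proved that $\|w\|_{L^2_tL^\infty_rL^2_\theta}\lesssim\|G_1\|_{L^1_tL^2}+D_2$, which gives $(c)$.
\end{proof}

We identify $z=z_1+iz_2$ with $(z_1,z_2)$, so that multiplication by $i$ becomes a real matrix $J$. We have $\cL(0,s)=0$ and $\cL(\rho,0)=(0,s)$. Define
$$\Pi z=\frac{1}{\la\rho,s\ra}\big(\la z_1,s\ra\rho,\ \la z_2,\rho\ra s\big).$$

\begin{thm}\label{lin}
There is $a_0>0$ such that, if $a(t)$ is real with $|a|\le a_0$, and $z\in C_tL^2$ solves $z_t=\cL z+a(t)Jz+F$, then
$$\|z\|_S+\|z/r\|_{L^2_tL^2}\lesssim\|z(0)\|_2+\|F\|_{S'}+\|\Pi z\|_{L^2_tL^2_3}.$$
\end{thm}

\begin{proof}
We may assume $T<\infty$. Write $\cL-\Pi=\cL_0+\cV$ with $\cL_0=J(\Delta_m-\kappa^2)$. Then $\cV$ maps $L^2_{-3}$ boundedly into $WL^2$. We let these operators act on $\mathbb{C}^2$-valued functions.

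\emph{Step 1.} The kernel of $e^{it\Delta_m}$ has modulus $|J_m(rr'/2t)|/(2t)\lesssim rr'/t^2$, where $J_m$ is the Bessel function. Hence
\begin{equation}\label{t2}
\|e^{t\cL_0}\|_{L^2_3\to L^2_{-3}}\lesssim\la t\ra^{-2},
\end{equation}
and for $t>0$ this operator is compact and norm continuous in $t$. It follows that $\mathcal R(\xi)=\int_0^\infty e^{-\xi t}e^{t\cL_0}dt$ is compact from $L^2_3$ to $L^2_{-3}$. It is norm continuous for $\re\xi\ge0$, analytic for $\re\xi>0$, and tends to $0$ as $|\xi|\to\infty$.

\emph{Step 2.} We claim that $I-\mathcal R(\xi)\cV$ is injective on $L^2_{-3}$ for $\re\xi\ge0$. Let $\phi=\mathcal R(\xi)\cV\phi$. Then $e^{im\theta}\phi\in H^2_{loc}$ and $(\cL-\Pi)\phi=\xi\phi$. Pairing with $(s,0)$ and $(0,\rho)$ gives
$$(1+\xi)\la\phi_1,s\ra=0,\qquad(1+\xi)\la\phi_2,\rho\ra=\la\phi_1,s\ra .$$
So $\Pi\phi=0$ and $\cL\phi=\xi\phi$.

If $\xi=0$ or $\re\xi>0$, then $\xi$ is in the resolvent set of $\cL_0$, and $e^{im\theta}\phi\in H^2$. For $\xi=0$ we get $\phi_1=0$ and $\phi_2\in\mathbb{C}s$, and hence $\phi=\Pi\phi=0$. For $\re\xi>0$ we have
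$$\la L_+\phi_1,\phi_1\ra\la L_-\phi_2,\phi_2\ra=-\xi^2|\la\phi_1,\phi_2\ra|^2 .$$
If $\phi_1\ne0$, both factors on the left are positive, by Corollary \ref{branch} and because $L_-\phi_2\ne0$. This forces $\xi^2<0$, which is false. So $\phi_1=0$, and then $\phi_2=0$.

Now let $\xi=\pm i\mu$ with $\mu>0$. Then $(z_1,z_2)=(\phi_1,\mp i\phi_2)$ gives a complex solution $(f,g)$ of (\ref{ev}). In these variables $\cL_0$ is diagonal. So $g$ is $(-\Delta_m+\kappa^2+\mu)^{-1}$ applied to a function in $WL^2$, and $f$ is a boundary value of $(-\Delta_m+\kappa^2-\mu)^{-1}$ applied to such a function. The radial Green functions show that $g$ decays exponentially and that, up to an exponentially small error at infinity,
$$f=0\quad(\mu<\kappa^2),\qquad f=Ar^{-m}\quad(\mu=\kappa^2),\qquad f=AH_m\big(r\sqrt{\mu-\kappa^2}\big)\quad(\mu>\kappa^2).$$
Here $A$ is a constant, $H_m$ is one of the two Hankel functions, and these asymptotics may be differentiated.

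The flux $r\im(\bar ff'+\bar gg')$ is constant, because (\ref{ev}) is a real symmetric system, and it vanishes at $r=0$. When $\mu>\kappa^2$, its limit at infinity is $\pm\frac2\pi|A|^2$, so $A=0$. In all three cases Theorem \ref{noev} applies to the real and imaginary parts of $(f,g)$. Thus $\phi=0$.

\emph{Step 3.} By the Fredholm alternative and Step 1, $(I-\mathcal R(\xi)\cV)^{-1}$ is bounded and analytic in the right half-plane. Define
$$K_aG(t)=\int_0^te^{J\int_{t'}^ta}\,e^{(t-t')\cL_0}G(t')\,dt' .$$
The Laplace transform turns $I-K_0\cV$ into $I-\mathcal R(\xi)\cV$. By the Paley-Wiener theorem, $I-K_0\cV$ has a bounded causal inverse on $L^2((0,\infty);L^2_{-3})$. It is therefore invertible on $L^2((0,T);L^2_{-3})$, uniformly in $T$. By (\ref{t2}),
$$\|(K_a-K_0)\cV\|\lesssim\int_0^\infty\min\{1,a_0t\}\la t\ra^{-2}dt ,$$
so the same holds for $I-K_a\cV$ when $a_0$ is small. Duhamel's formula reads
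$$(I-K_a\cV)z=e^{J\int_0^ta}e^{t\cL_0}z(0)+K_a(F+\Pi z).$$
The phase factors do not affect Lemma \ref{free}$(b)$. That lemma bounds the right side, and hence $z$, in $L^2_tL^2_{-3}$. Then $\cV z$ is bounded in $L^2_tL^2_3$, and a second application of the lemma completes the proof.
\end{proof}

\section{The proof of Theorem \ref{main}}

We use the local theory of de Laire and Gravejat \cite[Section 1.3]{dLG}. For $u_0+e_3\in H^3(\R^2)$ it gives a unique maximal solution on $[0,T_{\max})$, with $u+e_3\in L^\infty_tH^3$ and $u_t\in L^\infty_tH^1$ on compact subintervals, and
\begin{equation}\label{crit}
\int_0^{T_{\max}}\|\nabla u\|_\infty^2\,dt=\infty\qquad\text{if }T_{\max}<\infty .
\end{equation}
By uniqueness, $u=e^{m\theta R}v(t,r)$. In this section a dot denotes $d/dt$, and we write
$$|z|_e=|z_r|+|z|/r+|z| .$$
Note that $\|z\|_\infty^2\le2\|z_r\|_2\|z/r\|_2$.

\medskip
\emph{Step 1: decomposition.} For $h=h_\omega$ we use stereographic coordinates centered at the soliton:
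\begin{equation}\label{chart}
v=\frac{e^{\gamma R}}{\ell}\Big[\Big(1-\frac{|z|^2}4\Big)(s,0,c)+z_1(c,0,-s)+z_2(0,1,0)\Big],\qquad\ell=1+\frac{|z|^2}4 .
\end{equation}
An equivariant map which is $H^1$-close to $Q_{\omega_0}$ is uniformly close to it. For the horizontal components this follows from the inequality just noted. For $v_3$ it follows from the radial Sobolev inequality away from the origin, and from $|v|=1$ and continuity near the origin.

At $z=0$ and for fixed $v$, we have $\partial_\gamma z=-is$ and $\partial_\omega z=-\rho$. Since $\la\rho,s\ra\ne0$, the implicit function theorem gives $C^1$ functions $\gamma(t)$ and $\omega(t)$ such that
\begin{equation}\label{orth}
\la z_1,s\ra=\la z_2,\rho\ra=0,
\end{equation}
as long as $u(t)$ is $H^1$-close to the orbit of $Q_{\omega_0}$. From now on $h,s,c,\rho$ are evaluated at $\omega(t)$. At $t=0$ we have $\||z|_e\|_2+|\omega-\omega_0|\lesssim\varepsilon$. On an interval $[0,T]$ where the decomposition holds, put
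$$X=X(T)=\big\||z|_e\big\|_S+\|z/r\|_{L^2_tL^2}.$$
In Steps 2--4 we assume that $X$ is small and prove
\begin{equation}\label{boot}
X\lesssim\varepsilon+X^2 .
\end{equation}

The equations below are derived for $r>0$. Their unknowns are locally bounded and their source terms are locally integrable. So they hold on all of $\R^2$ in the sense of distributions, as one sees by testing with a cutoff depending on $\log r/\log r'$ and letting $r'\to0$.

\medskip
\emph{Step 2: the equation for $z$.} The chart (\ref{chart}) is conformal, with $|dv|=|dz|/\ell$, and it turns $v\times$ into multiplication by $i$. The vectors $v_r$, $Rv$ and $e_3-v_3v$ have coordinates $A$, $ik$ and $-k$, where
$$A=z_r+h'(1+z^2/4),\qquad k=s+cz-sz^2/4 .$$
The covariant derivative $D_r$ has the expression $\partial_r+h'z/2-\bar zA/(2\ell)$, and $\ell v_3=(1-|z|^2/4)c-sz_1$. For equivariant maps, (\ref{LL}) is
\begin{equation}\label{veq}
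v_t=v\times\big(D_rv_r+v_r/r+Bv_3(e_3-v_3v)\big).
\end{equation}
In the chart this becomes
$$z_t+i\dot\gamma k+\dot\omega\rho\Big(1+\frac{z^2}4\Big)=i\Big[A_r+\frac Ar+\Big(\frac{h'z}2-\frac{\bar zA}{2\ell}\Big)A-Bv_3k\Big].$$
Subtract $i\omega k$ from both sides and expand in $z$. The constant term on the right vanishes by (\ref{ode}). The linear term is
$$i\big[\Delta z-(Bc^2+\omega c)z+Bs^2z_1+ih'^2z_2\big]=\cL_\omega z .$$
Every quadratic term carries a factor $s$ or $h'$. Thus
\begin{equation}\label{zeq}
z_t=\cL_\omega z-i(\dot\gamma-\omega)k-\dot\omega\rho(1+z^2/4)+\mathcal N,
\end{equation}
where, by (\ref{dec}),
$$|\mathcal N|\lesssim B|s||z|^2+|h'||z||z_r|+|z||z_r|^2+B|z|^3\lesssim W|z||z|_e+|z||z|_e^2 .$$
In particular $\|\mathcal N\|_{S'}\lesssim X^2$.

Differentiate (\ref{orth}) in time. The terms coming from $\cL_\omega z$ vanish, because $L_-s=0$ and $L_+\rho=-s$. We obtain
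\begin{equation}\label{mod}
|\dot\omega|+|\dot\gamma-\omega|\lesssim\big\|W|z|_e\big\|_2^2 .
\end{equation}
The right side is $O(X^2)$ in $L^1_t\cap L^\infty_t$, and so $|\omega-\omega_0|\lesssim\varepsilon+X^2$.

Now $k=-z+O(W)$, and $\cL_\omega z=\cL_{\omega_0}z+i(\omega-\omega_0)z+O(|\omega-\omega_0|W|z|)$. Hence (\ref{zeq}) takes the form
\begin{equation}\label{zfrozen}
z_t=\cL_{\omega_0}z+i(\dot\gamma-\omega_0)z+F,\qquad\|F\|_{S'}\lesssim\varepsilon+X^2 .
\end{equation}
By (\ref{orth}), the projection $\Pi$ associated with $\omega_0$ satisfies $\|\Pi z\|_{L^2_3}\lesssim|\omega-\omega_0|\|Wz\|_2$. Theorem \ref{lin} therefore gives
\begin{equation}\label{low}
\|z\|_S+\|z/r\|_{L^2_tL^2}\lesssim\varepsilon+X^2 .
\end{equation}

\medskip
\emph{Step 3: the equation for the derivatives.} In the orthonormal frame $\ell\partial/\partial z_1$, $\ell\partial/\partial z_2$ we have $D_r=\partial_r+i\alpha$, where
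$$\alpha=\im\Big(\frac{h'z}2-\frac{\bar zA}{2\ell}\Big),\qquad|\alpha|\lesssim W|z|+|z||z_r| .$$
Let $\vartheta=-\int_r^\infty\alpha\,dr'$. Multiplying coordinates by $e^{i\vartheta}$, we pass to a frame in which $D_r=\partial_r$ and $D_t=\partial_t+ia$ with $a$ real. In this frame, $v_r$ and $e_3-v_3v$ have coordinates
$$\varphi=e^{i\vartheta}A/\ell,\qquad\chi=-e^{i\vartheta}k/\ell .$$
They satisfy $|\chi|^2=1-v_3^2$, $\chi_r=-v_3\varphi$ and $\partial_rv_3=\re(\bar\chi\varphi)$. By (\ref{veq}), $v_t$ has coordinate $w=i(\varphi_r+\varphi/r+Bv_3\chi)$. The relations $D_t\varphi=w_r$ and $D_t\chi=-v_3w$ become
\begin{align}
D_t\varphi&=i\big[\Delta\varphi-r^{-2}\varphi-Bv_3^2\varphi+B'v_3\chi+B\re(\bar\chi\varphi)\chi\big],\label{phi}\\
D_t\chi&=i\big[\Delta\chi-Bv_3^2\chi+\re(\bar\chi\varphi)\varphi\big].\label{chi}
\end{align}

The curvature of $S^2$ gives $a_r=-\im(\bar\varphi w)$. As $r\to\infty$, the quantities $z$, $z_t$ and $\vartheta_t$ tend to $0$, because $u_t\in H^1$. So $a$ has the same limit as the time connection $\dot\gamma c$ of the frame $e^{\gamma R}(c,0,-s)$, namely $-\dot\gamma$. Integrating, we find $a=-\dot\gamma+\mathfrak a$ with
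\begin{equation}\label{gauge}
\mathfrak a=\frac{B|\chi|^2-|\varphi|^2}2+\mathcal H\Big(|\varphi|^2-\frac{m^2}{r^2}|\chi|^2\Big),\qquad\mathcal Hf(r)=\int_r^\infty f(r')\frac{dr'}{r'} .
\end{equation}
By Minkowski's inequality, $\mathcal H$ is bounded on $L^p(r\,dr)$ for $1\le p<\infty$.

Fix a smooth function $b(r)$ which equals $1$ for $r\le r_e/2$ and $-1$ for $r\ge2r_e$, where $r_e$ belongs to the profile $h_{\omega_0}$. For either sign put
$$\nu=\pm mb/r,\qquad q^\pm=\varphi+\nu\chi .$$
By (\ref{phi}) and (\ref{chi}), $D_tq^\pm=i(\Delta_{m\pm1}-1)q^\pm+iF^\pm$, where
\begin{align*}
F^\pm={}&\Big(\frac{(m\pm1)^2}{r^2}+1-Bv_3^2\Big)q^\pm+\Big(2\nu'v_3-\frac1{r^2}\Big)\varphi\\
&+(B'v_3-\Delta\nu)\chi+\re(\bar\chi\varphi)(B\chi+\nu\varphi).
\end{align*}
Outside $[r_e/2,2r_e]$ we have $b^2=1$ and $bv_3\ge-1/2$, and this simplifies to
$$F^\pm=\Big(B\pm\frac{2m}{r^2(1+bv_3)}\Big)|\chi|^2q^\pm+\re(\bar\chi\varphi)(B\chi+\nu\varphi).$$
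Thus $F^\pm$ is a polynomial of degree at most three in $\varphi,\chi,\chi/r$ and their conjugates. Its coefficients are bounded and uniformly Lipschitz in $v_3$, and it is purely cubic outside $[r_e/2,2r_e]$.

The soliton $e^{\omega tR}Q_\omega$ obeys the same equations, with $\dot\gamma=\omega$, $\varphi=h'$, $\chi=-s$ and $w=i\omega s$. We mark its quantities by a subscript $\omega$. The relation $D_t\chi=-v_3w$ gives $\mathfrak a_\omega=\omega(1+c)$. So $\mathfrak a_\omega$, $q_\omega^\pm$ and $\partial_\omega q^\pm_\omega$ are $O(W)$. The difference $\tilde q^\pm=q^\pm-q^\pm_{\omega(t)}$ satisfies
\begin{equation}\label{qeq}
\begin{split}
\tilde q^\pm_t-i(\Delta_{m\pm1}-1+\dot\gamma)\tilde q^\pm={}&i(\dot\gamma-\omega)q^\pm_\omega-\dot\omega\,\partial_\omega q^\pm_\omega+i(F^\pm-F^\pm_\omega)\\
&-i\mathfrak a_\omega\tilde q^\pm-i(\mathfrak a-\mathfrak a_\omega)(q^\pm_\omega+\tilde q^\pm).
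\end{split}
\end{equation}

\medskip
\emph{Step 4: closing the estimate.} We have $|\vartheta|+|z|^2\lesssim\Theta:=\Theta_1+\Theta_2$, where
$$\Theta_1=\mathcal H(rW|z|),\qquad\Theta_2=\int_r^\infty|z||z_r|\,dr' .$$
These functions satisfy
\begin{equation}\label{Th}
\|\Theta_1\|_p\lesssim\|Wz\|_p\ \ (p=2,4),\qquad\|\Theta_1\|_\infty\lesssim\|z/r\|_2,\qquad\|\Theta_2\|_\infty\le\|z/r\|_2\|z_r\|_2 .
\end{equation}
The definitions of $\varphi$ and $\chi$ give
\begin{equation}\label{exp}
\varphi-h'=z_r+O\big(\Theta(W+|z_r|)\big),\qquad\chi+s=-cz+O\big(\Theta(|s|+|z|)\big).
\end{equation}
Put $Z=e^{im\theta}z$ and $\mathbf q^\pm=e^{i(m\pm1)\theta}\tilde q^\pm$. We have $(\partial_1\pm i\partial_2)Z=e^{i(m\pm1)\theta}(z_r\mp mz/r)$ and $(1-bc)/r=O(W)$. Therefore
\begin{equation}\label{err}
\mathbf q^\pm=(\partial_1\pm i\partial_2)Z+E^\pm,\qquad|E^\pm|\lesssim W|z|+\Theta(W+|z|_e).
\end{equation}
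By (\ref{Th}) and (\ref{low}),
\begin{equation}\label{errS}
\|E^\pm\|_S\lesssim\|z\|_S+X^2\lesssim\varepsilon+X^2 .
\end{equation}

Next we estimate the right side of (\ref{qeq}). Let $Y=|z|_e+W\Theta$, so that $\|Y\|_S\lesssim X$. By (\ref{exp}), each of $\varphi,\chi,\chi/r,v_3$ differs from its soliton value by $O(Y)$. The soliton values of the first three are $O(W)$. The structure of $F^\pm$ and formula (\ref{gauge}) then give
$$|\tilde q^\pm|\lesssim Y,\qquad|F^\pm-F^\pm_\omega|\lesssim WY+Y^3,\qquad\|\mathfrak a-\mathfrak a_\omega\|_{L^2_tL^2}\lesssim\|WY+Y^2\|_{L^2_tL^2}\lesssim X .$$
We place $Y^3$ and $(\mathfrak a-\mathfrak a_\omega)\tilde q^\pm$ in $L^{4/3}_tL^{4/3}$. All other terms carry a factor $W$. Using (\ref{mod}), we see that the right side of (\ref{qeq}) is $G_1+G_2$ with
\begin{equation}\label{G}
\|G_1\|_{L^2_tL^2_3}\lesssim X,\qquad\|G_2\|_{L_t^{4/3}L^{4/3}}\lesssim X^2 .
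\end{equation}
Lemma \ref{free}$(a)$, applied to $e^{i(t-\gamma)}\mathbf q^\pm$, yields
$$\|P_{>M}\mathbf q^\pm\|_S\lesssim\varepsilon+X^2+M^{-1/2}X .$$
For the low frequencies we have $\|(1-P_{>M})\nabla Z\|_S\lesssim M\|z\|_S$. Since $|z|_e\lesssim|Z|+|\nabla Z|$, these bounds together with (\ref{low}), (\ref{err}) and (\ref{errS}) give
$$X\le CM(\varepsilon+X^2)+CM^{-1/2}X,$$
with $C$ independent of $M\ge1$. Fixing $M$ large proves (\ref{boot}).

\medskip
\emph{Step 5: global existence.} The function $X(T)$ is continuous, and $X(0)\lesssim\varepsilon$. By (\ref{boot}) and a continuity argument, for small $\varepsilon$ the decomposition persists on $[0,T_{\max})$, with
$$X+\sup_t|\omega-\omega_0|\lesssim\varepsilon .$$
Suppose $T_{\max}<\infty$. By (\ref{G}) and Lemma \ref{free}$(c)$, $\tilde q^\pm\in L^2((0,T_{\max});L^\infty)$. But
$$|\nabla u|^2=|\varphi|^2+\frac{m^2}{r^2}|\chi|^2\lesssim1+|\tilde q^+|^2+|\tilde q^-|^2,$$
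which contradicts (\ref{crit}). So $T_{\max}=\infty$. By (\ref{mod}), $\dot\omega\in L^1$, and $\omega(t)$ has a limit $\omega_+$.

\medskip
\emph{Step 6: scattering.} By (\ref{zfrozen}), $Z_t-i(\Delta-1+\dot\gamma)Z\in S'$. By Lemma \ref{free}$(b)$ there is $Z_+=e^{im\theta}z_+$ such that
$$\|Z-Z_l\|_2\to0,\qquad\text{where }Z_l=e^{i\gamma(t)}e^{it(\Delta-1)}Z_+ .$$
By weak compactness, $\|Z_+\|_{H^1}\lesssim\varepsilon$. The free wave satisfies
$$\|Z_l/r\|_2+\|W\nabla Z_l\|_2\to0 .$$
Indeed, for $z_+\in C_c^\infty(0,\infty)$ this follows from the dispersive estimate and the pointwise bound $|Z_l|/r\le|\nabla Z_l|$, and the general case follows by density.

Let $D(t)=\|\nabla(Z-Z_l)\|_2$. Then $\|Wz\|_2\to0$ and $\|z/r\|_2\lesssim D+o(1)$. By (\ref{Th}) and (\ref{err}),
$$\|E^\pm(t)\|_2\lesssim\|Wz\|_2+\varepsilon\|z/r\|_2\lesssim\varepsilon D(t)+o(1).$$
We also have $\sup_t\|P_{>M}\mathbf q^\pm\|_2\to0$ as $M\to\infty$. This follows from Lemma \ref{free}$(a)$, because only the frequencies $\gtrsim M$ of the initial data and of $G_2$ contribute. By (\ref{err}),
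$$D\lesssim M\|Z-Z_l\|_2+\|P_{>M}\nabla Z_+\|_2+\sum_\pm\big(\|P_{>M}\mathbf q^\pm\|_2+\|E^\pm\|_2\big).$$
Let $t\to\infty$ and then $M\to\infty$. We get $\limsup D\le C\varepsilon\limsup D$, and so $D\to0$.

Consequently $\|W|z|_e\|_2+\|z\|_\infty\to0$, and (\ref{mod}) gives $\dot\gamma\to\omega_+$. By (\ref{chart}),
$$e^{-\gamma R}v=(s,0,c)+(-z_1,z_2,0)+y,\qquad|y|_e\lesssim(W+|z|)|z|_e,$$
so that $e^{m\theta R}y\to0$ in $H^1$. The contribution of the middle term to $u$ is $(-e^{i(m\theta+\gamma)}\bar z,0)$. This proves (\ref{scat}) with $\psi_+=-e^{im\theta}\bar z_+$. The bounds in the theorem follow from Step 5. \qed

\section{Applications to ferromagnets in an external field}

A constant magnetic field $H\in\R$ along the easy axis leads to the equation
\begin{equation}\label{LLH}
u_t=u\times\big(\Delta u+(\lambda u_3+H)e_3\big).
\end{equation}
The number of magnons of a configuration is $N(u)=\int_{\R^2}(1+u_3)\,dx$. The next result says that a perturbed soliton relaxes uniformly to a pure precession, although there is no damping, and it accounts for the magnons that are radiated.

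\begin{coro}
Let $u_0$ be as in Theorem \ref{main}, and let $u$ solve (\ref{LLH}) with $u(0)=u_0$. Then $u$ is global. With $\omega_+$, $\gamma$ and $\psi_+$ as in that theorem,
$$\lim_{t\to\infty}\big\|u(t)-e^{(\gamma(t)-Ht)R}Q_{\omega_+}\big\|_{L^\infty}=0,\qquad N(u_0)=N(Q_{\omega_+})+\tfrac12\|\psi_+\|_{L^2(\R^2)}^2 .$$
\end{coro}

\begin{proof}
The map $e^{HtR}u$ solves (\ref{LL}), so we may assume $H=0$. The first statement holds because $\|z\|_\infty\to0$ and $\omega(t)\to\omega_+$. For the second, note that $N(u)=\frac12\|u+e_3\|_{L^2(\R^2)}^2$, and that this is conserved:
$$\frac{d}{dt}N(u)=\int(u\times\Delta u)\cdot(u+e_3)\,dx=-\sum_j\int(u\times\partial_ju)\cdot\partial_ju\,dx=0 .$$
The free wave in (\ref{scat}) tends weakly to $0$ in $L^2$. So it is asymptotically orthogonal to $e^{\gamma R}Q_{\omega_+}+e_3$, and the identity follows.
\end{proof}

\end{document}
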